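\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\bq}{\begin{equation}}
\newcommand{\eq}{\end{equation}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
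\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dv}{div}

\title[Complete overturning for IPM]{Complete overturning of unstable stratified steady states for the incompressible porous media equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how far the Rayleigh--Taylor instability can carry a smooth solution of the two-dimensional incompressible porous media equation. Let $\rho_s(y)$ be a steady state on $\T\times(-1,1)$ or $\T\times\Rr$ with $\rho_s'>0$ in a bounded layer. Every stratified rearrangement of this layer is reached, up to any prescribed $L^2$ error and within time $O(|\log\eps|)$, by a smooth unforced solution that starts $\eps$-close to $\rho_s$ in $H^m$. In particular, an increasing density in the channel can be turned upside down, or mixed to any accuracy. Under boundary-compatibility conditions these solutions converge to $\rho_s$ as $t\to-\infty$. Reversing time gives global smooth solutions that start near the most unstable arrangement and converge to the stable one. The proof combines a large-data global existence theorem for the transverse flow equilibrium model with a justification of this model as a high-frequency limit.
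\end{abstract}

\maketitle

\section{Introduction}
A fluid of variable density that seeps through a homogeneous medium under gravity is governed by the incompressible porous media (IPM) equation
\begin{subequations}\label{IPM}
\begin{align}
&\p_t\rho+u\cdot\na\rho=0\quad\text{in }\Omega,\\
&u+\na p=-\rho e_2,\quad \dv u=0\quad\text{in }\Omega,\\
&u\cdot n=0\quad\text{on }\p\Omega.
\end{align}
\end{subequations}
We take $\Omega=\T\times J$, where $\T=\Rr/2\pi\mathbb Z$ and $J=(-1,1)$ (the periodic channel) or $J=\Rr$ (the infinite cylinder). The velocity is
\[
u=\na^\perp\psi=(\p_y\psi,-\p_x\psi),\qquad \Delta\psi=\p_x\rho,\qquad \psi\vert_{\p\Omega}=0.
\]
Any profile $\rho_s(y)$ is a steady state, and we always assume $\rho_s'\in W^{\infty,\infty}(J)$. A solution is called smooth if $\rho-\rho_s$ is continuous in time with values in every $H^m(\Omega)$. By the standard local theory, smooth data give smooth solutions, which can be continued as long as $\|\rho-\rho_s\|_{H^3}$ stays bounded. The equation is reversible: if $\rho(t)$ is a solution, so is $-\rho(-t)$.

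The flow rearranges the density and lowers the potential energy $\int_\Omega\rho y$. If $\rho_s$ is increasing in the channel, then $\rho_s(y)$ has the largest potential energy among its rearrangements and $\rho_s(-y)$ has the smallest. In the physical picture, the Rayleigh--Taylor instability takes the fluid from the first state to the second.

Both ends of this picture are well understood. Asymptotic stability of decreasing profiles was proven by Elgindi \cite{Elgindi} and by Castro, C\'ordoba, and Lear \cite{CCL}, and sharpened in \cite{Park,BJPW,BMN,BCSW,LL}. Banihashemi, Mohammadkhani, and Nguyen \cite{BMN} proved that $\sup\rho_s'>0$ implies nonlinear instability in the channel, and also in the cylinder under a gap condition at infinity. In their theorem an $H^m$-small perturbation reaches a fixed $L^2$ distance from $\rho_s$ in logarithmic time. That distance is small, because the solution is followed only while it is a perturbation of a growing mode.

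Much less is known in between. Kiselev and Yao \cite{KY} obtained growth of Sobolev norms for solutions that are assumed to stay smooth. Such an assumption is a real restriction: following the forced constructions in \cite{CMZ,ABC}, Zheng \cite{Zheng} and Dai \cite{Dai} constructed smooth unforced solutions on $\T^2$ that blow up in finite time. Macroscopic mixing has been described by relaxation and convex integration \cite{Otto,Sze,CCF,CFG}, but these methods concern weak solutions issuing from a discontinuous interface. For a smooth solution, level sets cannot reconnect and the light fluid on the bottom wall stays there forever. It is therefore not clear that a smooth solution starting near the unstable state can get anywhere near the stable one. We show that it can, and we identify all stratified states that can be approached.

\begin{theo}[Periodic channel, informal version]\label{intro:1}
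Let $\Omega=\T\times(-1,1)$, $\rho_s'>0$, and $3\le m\in\Nn$.

1) There are smooth solutions that start arbitrarily close to $\rho_s(y)$ in $H^m$ and come arbitrarily close to $\rho_s(-y)$ in $L^2$.

2) A stratified density is a weak limit of states reached from vanishingly small perturbations of $\rho_s$ if and only if it is a mixture of $\rho_s$.

3) If $-\rho_s$ satisfies the hypotheses of the stability theorem in \cite{BMN}, these solutions can be chosen to exist for all negative times and to converge to $\rho_s$ as $t\to-\infty$.
\end{theo}

\begin{theo}[Unstable layer, informal version]\label{intro:2}
In the channel or the cylinder, let $\rho_s'>0$ on a bounded interval, with no sign condition elsewhere. Every stratified rearrangement of this layer is reached, up to any given $L^2$ error, by a perturbation of size $\eps$ in $H^m$ within time $O(|\log\eps|)$.
\end{theo}

The precise statements are Theorem \ref{theo:main} and Corollaries \ref{coro:channel} and \ref{coro:ancient}. They replace the small escape distance of \cite{BMN} by the largest one that conservation of the distribution of $\rho$ allows in the setting of Theorem \ref{intro:1}. In that setting the instability can release all of the available potential energy, up to an arbitrarily small remainder. For $\rho_s=\tanh y$ on the cylinder, the escape distance is unbounded. Read backward in time, Theorem \ref{intro:1} 3) is a global regularity result for data far from the stable equilibrium.

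The perturbations are specially prepared, and we make no claim about generic data or about regularity after the overturning. For a non-monotone profile we rearrange an unstable layer, but we do not sort the whole profile.

Our solutions consist of $N\gg1$ thin vertical fingers. We prescribe the final state and solve backward in time. The formal limit $N\to\infty$ is the transverse flow equilibrium (TFE) model \eqref{TFE}. In Section \ref{sec:TFE} we find a continuum of Riemann invariants for this model. We use them to prove that a class of large data, rich enough to approximate every rearrangement, gives solutions that are global in the past and converge exponentially to $\rho_s$. In Section \ref{sec:IPM} we pass from TFE to IPM on a time interval of length $\log N$. The density gradient is of size $N$, so the usual energy estimate would lose a factor $e^{CN|t|}$. However, the pressure Hessian of vertical fingers is bounded, and this reduces the loss to a power of $N$.

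Several ingredients have precedents. The TFE model goes back to Wooding \cite{Wooding}; see also \cite{Yortsos}. Menon and Otto \cite{MO} analyzed it in the presence of diffusion. A formal derivation from IPM is given in \cite{PTE}, and a rigorous thin-domain limit for a two-phase model with Brinkman regularization is in \cite{AJ}. The sorting property of Toda flows is classical \cite{Brockett,BFR}, and Khesin and Modin \cite{KM} interpreted the continuous Toda flow as a porous-media-type equation. Riemann invariants given by the argument of a Cauchy transform are known for long-wave equations \cite{Teshukov}; the underlying correspondence is the Markov--Krein transform \cite{Kerov}. High-order approximate solutions were used against exponential growth by Grenier \cite{Grenier}. That the pressure Hessian governs the linearized IPM flow is the key observation of Zheng \cite{Zheng}, and our $L^2$ estimate is written in the displacement variables of that paper.

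\section{Thin fingers in an unstable layer}\label{sec:TFE}
In this section $I=[y_1,y_2]\subset J$ is a compact interval on which $\rho_s'>0$. We set
\[
S=[s_1,s_2]=\rho_s(I),\qquad \nu=\rho_s^{-1}:S\to I,\qquad \mu=\nu',\qquad \delta=\tfrac12\min_I\rho_s'.
\]
Let $\cP$ be the class of smooth functions on $\Omega\times(-\infty,0]$ that vanish for $y\notin I$ and each of whose spatial derivatives is bounded by a polynomial in $|t|$. Let $\cD=e^{\delta t}\cP$. We write $\bar f$ for the average in $x$, $\proj f=f-\bar f$, $\p_x^{-1}$ for the primitive with zero average, and
\[
\{f,g\}=\na^\perp f\cdot\na g=f_yg_x-f_xg_y.
\]

If $\rho=\vr(Nx,y,t)$ and $\psi=N^{-1}\vp(Nx,y,t)$, then \eqref{IPM} becomes
\bq\label{scaled}
\p_t\vr+\{\vp,\vr\}=0,\qquad \vp_{xx}+N^{-2}\vp_{yy}=\vr_x.
\eq
Dropping the term with $N^{-2}$ gives the TFE model
\bq\label{TFE}
\p_t\vr+\{\vp,\vr\}=0,\qquad \vp=\p_x^{-1}\proj\vr,
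\eq
whose vertical velocity is $\bar\vr-\vr$. The function $\vr=b(y,t)+a(y,t)\cos x$ solves \eqref{TFE} if $(a,b)$ solves the dispersionless Toda system
\bq\label{Toda}
a_t=ab_y,\qquad b_t=aa_y.
\eq

\begin{lemm}\label{lemm:Toda}
System \eqref{Toda} has a solution $(a^\circ,b^\circ)$ for $t\le0$ such that $a^\circ,\,b^\circ-\rho_s\in\cD$, $a^\circ>0$ in $(y_1,y_2)$, and $\p_y(b^\circ\pm a^\circ)>0$ on $I$.
\end{lemm}

We fix such a solution; it will describe the two ends of the layer. Since $b^\circ+a^\circ\cos x$ is transported by an area-preserving flow and tends to $\rho_s$, it is equimeasurable with $\rho_s$ on $\T\times I$. In the bulk of the layer we need general horizontal profiles. We parametrize them by an angle $\beta\in\T$, and $\av{\cdot}$ denotes the average in $\beta$.

\begin{defi}\label{defi:finger}
A finger state is a function $\vr^0$, equal to $\rho_s$ for $y\notin I$ and given for $y\in I$ by
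\bq\label{param}
\vr^0(x,y)=b(y)+a(y)\cos\beta,\qquad x=\int_0^\beta\mm(\beta',y)\,d\beta',
\eq
where $a$, $b$, $\mm$ are smooth and

(i) $a>0$ in $(y_1,y_2)$, and $r_\pm:=b\pm a$ satisfy $\p_yr_\pm>0$ on $I$;

(ii) $\mm$ is positive and even in $\beta$, and $\av{\mm}=1$;

(iii) $(a,b,\mm)=(a^\circ(\cdot,0),b^\circ(\cdot,0),1)$ near $y_1$ and $y_2$;

(iv) $\vr^0$ is equimeasurable with $\rho_s$ on $\T\times I$.
\end{defi}

There is no smallness assumption, and $\vr^0$ has to increase in $y$ only along the lines $x=0$ and $x=\pi$. The two main results of this section are as follows.

\begin{theo}[Global sorting]\label{theo:TFE}
For every finger state $\vr^0$, equation \eqref{TFE} has a smooth solution for all $t\le0$ with $\vr(0)=\vr^0$ and $\vr-\rho_s\in\cD$.
\end{theo}

\begin{prop}[Density of finger states]\label{prop:dense}
Every positive measure $\Pi$ on $I\times S$ with marginals $dy$ and $\mu(s)ds$ is a weak limit of measures $f(y,s)\,dy\,ds$, where $f(y,\cdot)$ is the probability density of the values of $\vr^0(\cdot,y)$ for some finger state $\vr^0$.
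\end{prop}

\subsection{The Toda solution}
\begin{proof}[Proof of Lemma \ref{lemm:Toda}]
Fix $A\in C^\infty(J)$, positive in $(y_1,y_2)$ and zero elsewhere. Let $O_n$ stand for any function that vanishes for $y\notin I$ and all of whose $y$-derivatives are $O(e^{n\delta t})$. Starting from $b_0=\rho_s$, define
\[
a_n=A\exp\Big(t\rho_s'+\int_{-\infty}^t\p_y(b_n-\rho_s)\,dt'\Big),\qquad b_{n+1}=\rho_s+\int_{-\infty}^ta_n\p_ya_n\,dt'.
\]
By induction, $a_n=O_1$ and $b_{n+1}-b_n=O_{2n+2}$. Thus $(a_n,b_n)$ satisfies the first equation in \eqref{Toda} exactly and the second up to $O_{2n+2}$.

Let $(a,b)$ solve the symmetric hyperbolic system \eqref{Toda} with $(a,b)=(a_n,b_n)$ at $t=-j$. The difference $e=(a-a_n,b-b_n)$ vanishes outside $I$ and obeys
\[
\p_te_1=a\,\p_ye_2+e_1\p_yb_n,\qquad \p_te_2=a\,\p_ye_1+e_1\p_ya_n+O_{2n+2}.
\]
For $k\ge2$ the energy method gives
\[
\frac{d}{dt}\|e\|_{H^k}\le\Big(\max_I\rho_s'+C_k\|e\|_{H^2}+C_{k,n}e^{\delta t}\Big)\|e\|_{H^k}+C_k\|e\|_{H^{k-1}}+C_{k,n}e^{(2n+2)\delta t},
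\]
with $C_k$ independent of $n$. Fix $n$ such that $(2n+2)\delta>\max_I\rho_s'+C_2+2$. A continuity argument gives $t_0<0$ and $C$, independent of $j$, such that $\|e\|_{H^2}\le Ce^{(2n+2)\delta t}$ on $[-j,t_0]$. By induction on $k$, the same decay holds in every $H^k$.

Letting $j\to\infty$ along a subsequence, we obtain a solution on $(-\infty,t_0]$ with $a,\,b-\rho_s=O_1$. Integrating $a_t=ab_y$ before taking the limit shows that
\[
a=A\exp\Big(t\rho_s'+\int_{-\infty}^t\p_y(b-\rho_s)\,dt'\Big),
\]
so $a>0$ in $(y_1,y_2)$. Also $\p_y(b\pm a)>0$ on $I$ for very negative $t$. A shift in time completes the proof.
\end{proof}

\subsection{Riemann invariants and global existence}
Let $\cH$ be the conjugation operator in $\beta$, so that $\cH\cos n\beta=\sin n\beta$ and $\cH\sin n\beta=-\cos n\beta$ for $n\geq 1$, and $\cH1=0$. For real $g$, the function $g+i\cH g$ extends holomorphically to the unit disc in the variable $z=e^{i\beta}$, with value $\av g$ at $z=0$. We consider the following system for $a(y,t)$, $b(y,t)$, and $\gamma(\beta,y,t)$:
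\bq\label{sys}
a_t+ca_y=ab_y,\qquad b_t+cb_y=aa_y,\qquad D\gamma=0,\qquad c=a\av{\gamma\sin\beta}.
\eq
Here
\[
D=\p_t+V\cdot\na_{\beta,y},\qquad V=(a_y\sin\beta,\ c-a\cos\beta),\qquad \dv V=c_y.
\]
The first two equations in \eqref{sys} are equivalent to
\bq\label{eq:r}
\p_tr_\pm+(c\mp a)\p_yr_\pm=0,\qquad r_\pm=b\pm a,
\eq
and a direct computation shows that they imply $D(b+a\cos\beta)=0$.

\begin{lemm}\label{lemm:inv}
Let $(a,b,\gamma)$ be a smooth solution of \eqref{sys} with $\gamma$ odd in $\beta$ and $|\gamma|<\pi/2$. Set
\[
M=\exp(-\cH\gamma+i\gamma),\qquad \mm=\RE M.
\]
Then $\mm$ is positive and even, $\av\mm=1$, $c=a\av{\mm\cos\beta}$, and $D\mm=-c_y\mm$. The function $\vr$ defined from $(a,b,\mm)$ by \eqref{param} solves \eqref{TFE}, and its particle paths correspond to the integral curves of $D$.
\end{lemm}
\begin{proof}
The function $L=-\cH\gamma+i\gamma$ is holomorphic in the disc, and $L=L_1z+O(z^2)$ with $L_1=2\av{\gamma\sin\beta}$. Hence $M=1+L_1z+O(z^2)$, which gives $\av\mm=1$ and $a\av{\mm\cos\beta}=aL_1/2=c$. Positivity and evenness of $\mm$ follow from the assumptions on $\gamma$. On $|z|=1$ we have
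\[
DL=L_t+\Big(c-\frac a2(z+z^{-1})\Big)L_y+\frac{a_y}2(z^2-1)L_z.
\]
Because $L(0)=0$, the right side is holomorphic in the disc, and its value at $z=0$ is $-\p_y(aL_1/2)=-c_y$. Its imaginary part on the circle is $D\gamma=0$. So it is the constant $-c_y$, and $D\mm=-c_y\mm$.

The last identity reads $\p_t\mm+\dv(V\mm)=0$. The change of variables \eqref{param} sends $\mm\,d\beta\,dy$ to $dx\,dy$, so it turns the flow of $V$ into an area-preserving flow that transports $\vr$. The vertical velocity is $c-a\cos\beta=\bar\vr-\vr$, and the horizontal velocity is odd in $x$. The velocity field is therefore $\na^\perp\p_x^{-1}\proj\vr$.
\end{proof}

Given a finger state, the function $\mm+i\cH\mm$ is holomorphic in the disc, has positive real part, and equals $1$ at the origin. Thus $\gamma=\arg(\mm+i\cH\mm)$ is smooth and odd, $\gamma_0:=\max|\gamma|<\pi/2$, and $\mm=\RE\exp(-\cH\gamma+i\gamma)$. We take this $\gamma$ as the data for \eqref{sys} at $t=0$, and extend $(a,b,\gamma)$ by $(0,\rho_s,0)$ outside $I$.

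\begin{prop}\label{prop:global}
With these data, \eqref{sys} has a smooth solution for all $t\le0$. It equals $(0,\rho_s,0)$ outside $I$ and satisfies $|\gamma|\le\gamma_0$, $a>0$ in $(y_1,y_2)$, and $\sigma_\pm:=\p_yr_\pm>0$ on $I$. Moreover,
\bq\label{nested}
r_-(y,0)\le r_-(y,t)\le\rho_s(y)\le r_+(y,t)\le r_+(y,0).
\eq
\end{prop}
\begin{proof}
{\bf 1.} Write $\vr=b+a\cos\beta$ and $[f,g]=f_yg_\beta-f_\beta g_y$. If $Df=Dg=0$, then $[f,g]$ solves the continuity equation with velocity $V$. Integration by parts in $\beta$ gives
\bq\label{avW}
\av{[\vr,\gamma]}=\p_y\big(a\av{\gamma\sin\beta}\big).
\eq
We therefore take $(r_+,r_-,W)$ as unknowns and solve \eqref{eq:r} together with
\bq\label{eq:W}
\p_tW+\dv(VW)=0,\qquad c=\int_{y_1}^y\av W\,dy',\qquad W\vert_{t=0}=[\vr,\gamma]\vert_{t=0}.
\eq
If $r_\pm-\rho_s\in H^{k+1}$ and $W\in H^k$, then $a,c\in H^{k+1}$ and $V\in H^k$. So no derivative is lost, and the usual iteration for transport equations gives a local smooth solution. The integral of $W$ remains zero, and $a$, $c$, $W$, $b-\rho_s$ vanish outside $I$. By the standard commutator estimates, the solution can be continued as long as $\|r_\pm\|_{C^2(I)}+\|W\|_{C^1}$ is bounded.

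Next solve $D\gamma=0$. Then $[\vr,\gamma]=W$ by uniqueness for the continuity equation, and \eqref{avW} yields $c=a\av{\gamma\sin\beta}$. We have solved \eqref{sys}. The oddness of $\gamma$, the bound $|\gamma|\le\gamma_0$, and the positivity of $a$ are preserved.

{\bf 2.} We derive bounds on any bounded interval of negative times. By Lemma \ref{lemm:inv}, $w=W/\mm$ satisfies $Dw=0$. Since $\av\mm=1$,
\[
|c_y|=|\av{w\mm}|\le\|w(0)\|_{L^\infty}.
\]
Hence $\mm$ is bounded above and below. Differentiating \eqref{eq:r} gives
\bq\label{Riccati}
-\big(\p_t+(c\mp a)\p_y\big)\sigma_\pm=\Big(c_y+\frac{\sigma_\mp-\sigma_\pm}2\Big)\sigma_\pm.
\eq
Thus $\sigma_\pm$ remain positive on $I$. As $t$ decreases, $\max_I\max(\sigma_+,\sigma_-)$ grows at most exponentially, because the quadratic term is nonpositive where this maximum is attained. This is where the direction of time matters.

Let $g$ be $\gamma$ or $w$. Differentiating $Dg=0$, we find
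\[
Dg_\beta=b_yg_\beta-[\vr,g],\qquad Dg_y=-(c_y-a_y\cos\beta)g_y-a_{yy}\sin\beta\,g_\beta.
\]
Since $[\vr,g]/\mm$ is transported, the first equation shows that $g_\beta$ is bounded. We also have $|M|\le\mm/\cos\gamma_0$ and $\mm_y=\RE\big(M(-\cH\gamma_y+i\gamma_y)\big)$. The $L^2$ bound for $\cH$ then gives
\[
|c_{yy}|=|\av{w_y\mm+w\mm_y}|\le C\big(\|w_y\|_{L^\infty}+\|\gamma_y\|_{L^\infty}\big).
\]
The equations for $\gamma_y$ and $w_y$, together with the $y$-derivative of \eqref{Riccati}, now yield a linear Gr\"onwall inequality for the supremum norm of $(\gamma_y,w_y,\p_y\sigma_+,\p_y\sigma_-)$. So these quantities are bounded, and so are $\na V$ and $c_{yy}$. From $D\mm=-c_y\mm$ we then bound $\na\mm$, and hence $\na W$. The solution is therefore global for $t\le0$.

{\bf 3.} Since $|c|\le a$ and $\sigma_\pm>0$, \eqref{eq:r} gives $\p_tr_+\ge0\ge\p_tr_-$. All the fluid in the layer below height $y$ has density at most $r_+(y,t)$. By equimeasurability, $y\le\nu(r_+(y,t))$. In the same way $y\ge\nu(r_-(y,t))$. This proves \eqref{nested}.
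\end{proof}

\subsection{Convergence to the steady state}
The bounds just obtained grow with $|t|$. To get uniform ones we use a second family of invariants.

At each time, $\vr$ has no critical point in $\T\times I$. For $s\in(s_1,s_2)$, the set $\{\vr=s\}\cap(\T\times I)$ is a closed curve, symmetric in $x$. It climbs monotonically from its lowest point on $x=0$ to its highest point on $x=\pi$. By equimeasurability and the coarea formula, the flow of $\na^\perp\vr$ goes around this curve in time $2\pi\mu(s)$. Let $\vt$ be the time elapsed from the lowest point, divided by $\mu(s)$. Then $(\vt,\vr)$ is a diffeomorphism from $\T\times(y_1,y_2)$ onto $\T\times(s_1,s_2)$, and $dx\,dy=\mu(s)\,d\vt\,ds$.

The TFE flow preserves area, $\vr$, and the line $x=0$, so it transports $\vt$. As a function of $\beta$, $\vt$ is odd and maps $[0,\pi]$ onto itself. Hence
\[
\Theta:=\mu(\vr)(\vt-\beta)
\]
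is odd, periodic, and bounded by $\pi\max_S\mu$. We also introduce the smooth function
\[
K(a,b,s)=\Big\langle\int_{s_1}^{b+a\cos\beta}\frac{\mu(s')-\mu(s)}{s'-s}\,ds'\Big\rangle.
\]

\begin{lemm}\label{lemm:hodo}
There is a smooth function $\Psi$ on $\T\times(s_1,s_2)$, even in its first variable, such that for all $t\le0$ and $y\in(y_1,y_2)$,
\begin{align}
\mu(\vr)\log a+K(a,b,\vr)+\cH\Theta-t&=\Psi(\vt,\vr),\label{H1}\\
\av{\nu(\vr)}+a\av{\Theta\sin\beta}&=y.\label{H2}
\end{align}
\end{lemm}
\begin{proof}
Let $F(y,s,t)\,ds$ be the distribution of $\vr$ under $dx\,dy'/2\pi$ on $\T\times(y_1,y)$. Then $F=\mu$ for $s_1<s<r_-$, and $F=0$ for $s>r_+$. In the band $r_-<s<r_+$ we have $F=\mu(s)\vt/\pi$, where $s=b+a\cos\beta$ with $0<\beta<\pi$. Equivalently,
\bq\label{Fsplit}
F(s)=\mu(s)\av{1_{\{s_1<s<b+a\cos\beta'\}}}+\frac1\pi\Theta(\beta)1_{\{r_-<s<r_+\}},
\eq
where the average is taken in $\beta'$. The identity $\int F\,ds=y-y_1$ is \eqref{H2}.

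For $\IM\lambda>0$ set
\[
\Xi=\int\frac{F(y,s',t)}{s'-\lambda}\,ds'=\int_{y_1}^y\overline{(\vr-\lambda)^{-1}}\,dy',
\]
where the bar is the $x$-average. The function $(\vr-\lambda)^{-1}$ is transported, and the vertical velocity $\bar\vr-\vr$ vanishes at $y_1$. Therefore
\[
\p_t\Xi=-\overline{(\bar\vr-\vr)(\vr-\lambda)^{-1}}=1-(\bar\vr-\lambda)\p_y\Xi.
\]
Since $F$ is bounded, and smooth in the band, we may let $\lambda$ tend to a point $s$ of the band. We obtain
\[
\big(\p_t+(\bar\vr-s)\p_y\big)\Big(\mathrm{p.v.}\!\int\frac{F(s')}{s'-s}\,ds'-t\Big)=0.
\]
Thus the quantity in parentheses is constant along particle paths.

We evaluate it using \eqref{Fsplit} and the classical formulas
\[
\av{\log|\cos\beta'-\cos\beta|}=-\log2,\qquad
\frac1\pi\,\mathrm{p.v.}\!\int_0^\pi\frac{\sin n\beta'\,\sin\beta'}{\cos\beta'-\cos\beta}\,d\beta'=-\cos n\beta\quad(n\ge1).
\]
The first term in \eqref{Fsplit} contributes $\mu(s)\log\frac{a}{2(s-s_1)}+K(a,b,s)$, and the second contributes $\cH\Theta$. Functions of $s$ alone are transported. So the left side of \eqref{H1} is transported for $\sin\beta\neq0$, and everywhere by continuity. At $t=0$ it is smooth and even, and its expression in the coordinates $(\vt,\vr)$ defines $\Psi$.
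\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:TFE}]
By Lemma \ref{lemm:inv} and Proposition \ref{prop:global}, it remains to prove that $\vr-\rho_s\in\cD$.

{\bf 1.} We first treat a neighborhood of $y_1$; the other end is symmetric. At $t=0$, $\gamma$ vanishes near $y_1$, hence on all particles whose density is close to $s_1$. By \eqref{nested}, there is $y_3>y_1$ such that $\gamma=0$ on $[y_1,y_3]$ for all $t\le0$. There $c=0$, $\mm=1$, and $(a,b)$ solves \eqref{Toda}. After decreasing $y_3$, its data on $[y_1,y_3]$ are those of $(a^\circ,b^\circ)$.

Define $y^*(t)$ by $r_-(y^*(t),t)=r_-(y_3,0)$. As $t$ decreases, $y^*$ moves to the left with speed $a$. By \eqref{nested}, $y^*(t)\ge\nu(r_-(y_3,0))>y_1$. The difference $e=(a-a^\circ,b-b^\circ)$ satisfies
\[
\p_t(e_1,e_2)=a\,\p_y(e_2,e_1)+O(|e|).
\]
In the backward $L^2$ estimate on $[y_1,y^*(t)]$, the boundary term vanishes at $y_1$ and has the favorable sign at $y^*$. Hence $e=0$ there. So $\vr=b^\circ+a^\circ\cos x$ on a fixed neighborhood of $y_1$ in $I$, for all $t\le0$.

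{\bf 2.} Now let $y$ range over a compact interval $I'\subset(y_1,y_2)$. All bounds below are uniform in $y\in I'$ and $t\le0$. By \eqref{nested}, $\vr$ stays in a compact subset of $(s_1,s_2)$, so $\Psi$ and its derivatives are bounded. Averaging \eqref{H1} in $\beta$ gives $\av{\mu(\vr)}\log a=t+O(1)$. Since $\max_S\mu=1/(2\delta)$ and $\av{\mu(\vr)}=\mu(b)+O(a)$, it follows that
\bq\label{adecay}
a\le Ce^{2\delta t},\qquad \ell:=\log a-\frac{t}{\mu(b)}=O(1).
\eq
Differentiate \eqref{H1} in $\beta$, using $\vt=\beta+\Theta/\mu(\vr)$ and $\vr_\beta=-a\sin\beta$. The result is
\[
\cH\Theta_\beta-q\,\Theta_\beta=h,\qquad q=\frac{\p_\vt\Psi(\vt,\vr)}{\mu(\vr)},
\]
where $h$ is a smooth function of $\beta$ and of the bounded quantities $\Theta$, $a$, $b$, $a\log a$. The coefficient $q$ is odd and bounded. By Lemma \ref{lemm:RH} (ii), $\Theta$ is bounded in $C^{0,\alpha}(\T)$ for some $\alpha\in(0,1)$. If $\Theta$ is bounded in $C^{k,\alpha}(\T)$, then so are $q$ and $h$, and Lemma \ref{lemm:RH} (i) bounds $\Theta$ in $C^{k+1,\alpha}(\T)$. Hence all $\beta$-derivatives of $\Theta$ are bounded.

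{\bf 3.} Fix $k$ and substitute $a=e^{\ell+t/\mu(b)}$. Then \eqref{H1}--\eqref{H2} take the form
\bq\label{implicit}
\mathcal G_t(\ell,\Theta,b)=(0,y),
\eq
where $\mathcal G_t$ is a smooth map from an open subset of $\Rr\times C^{k,\alpha}_{\rm odd}\times\Rr$ to $C^{k,\alpha}_{\rm even}\times\Rr$. It does not depend on $y$. Each occurrence of $a$ is exponentially small as $t\to-\infty$, and differentiation in $b$ only produces powers of $t$. So, on bounded sets with $b$ in a compact subset of $(s_1,s_2)$, $\mathcal G_t$ converges with all its derivatives to
\[
\mathcal G_{-\infty}(\ell,\Theta,b)=\Big(\mu(b)\ell+K(0,b,b)+\cH\Theta-\Psi\big(\beta+\Theta/\mu(b),b\big),\ \nu(b)\Big).
\]
The differential of $\mathcal G_{-\infty}$ is triangular. One diagonal entry is $\mu(b)>0$. The other is
\[
(\dot\ell,\dot\Theta)\mapsto\mu(b)\dot\ell+\cH\dot\Theta-q\dot\Theta
\]
with $q$ odd and bounded in $C^{k,\alpha}$, and it has a bounded inverse by Lemma \ref{lemm:RH} (i). Thus, for $t\le-T_k$, the differential of $\mathcal G_t$ at the solution has a uniformly bounded inverse. Differentiating \eqref{implicit} repeatedly in $y$, we find that all $y$-derivatives of $(\ell,\Theta,b)$ are bounded in $\Rr\times C^{k,\alpha}\times\Rr$. On $[-T_k,0]$ the same holds by smoothness.

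Consequently all derivatives of $a$, $b$, and $\vt-\beta$ in $(\beta,y)$ are bounded. Since $\gamma$ is transported, it is a fixed smooth function of $(\vt,\vr)$. So all derivatives of $\gamma$, $\mm$, and $1/\mm$ are bounded as well. By \eqref{param}, all $(x,y)$-derivatives of $\vr$ are bounded on $\T\times I'$. Finally, $|\vr-\rho_s|\le2a\le Ce^{2\delta t}$ by \eqref{nested} and \eqref{adecay}. Interpolation shows that every derivative of $\vr-\rho_s$ is $O(e^{\delta t})$ on $\T\times I'$. Together with Step 1, this proves the theorem.
\end{proof}

\subsection{Density of finger states}
\begin{proof}[Proof of Proposition \ref{prop:dense}]
Given $r_\pm$ as in Definition \ref{defi:finger}, let $B=\{(y,s):r_-(y)<s<r_+(y)\}$ and
\[
\mathsf A(y,s)=\frac{1_B}{\pi\sqrt{(r_+-s)(s-r_-)}}.
\]
The density of the values of \eqref{param} is $f=\mm\,\mathsf A$. Conversely, suppose that $f=\theta(y)\mathsf A+f^\sharp$, where $\theta>0$ is smooth and equals $1$ near $\p I$, and $f^\sharp\in C_c^\infty(B)$. Suppose also that $f>0$ on $B$, $\int f\,ds=1$, and $\int f\,dy=\mu$. Then $\mm=f/\mathsf A$ defines a finger state. We write $r^\circ_\pm$, $B^\circ$, $\mathsf A^\circ$ for the objects associated with $(a^\circ,b^\circ)$ at $t=0$. Recall that $\int\mathsf A^\circ dy=\mu$.

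{\bf 1.} Let $I'\subset(y_1,y_2)$ and $S'\subset(s_1,s_2)$ be compact intervals. We construct a finger state with $I'\times S'\subset B$. Take $r_\pm=r^\circ_\pm\circ\lambda_\pm$, where $\lambda_-\le\mathrm{id}\le\lambda_+$ are increasing diffeomorphisms of $I$ that equal the identity outside a compact interval $I''\subset(y_1,y_2)$. We can choose them so that $B\supset I'\times S'$, and $B\supset B^\circ$ automatically.

Let $\chi\in C_c^\infty((y_1,y_2))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $I''$. Choose probability densities $\phi_\kappa\in C_c^\infty((-1,1))$, with $\phi_\kappa\ge\frac14$ on $[-\frac12,\frac12]$, that converge in $L^1$ to $(\pi\sqrt{1-z^2})^{-1}$ as $\kappa\to0$. Set
\[
\mathsf K=\frac1{a^\circ}\phi_\kappa\Big(\frac{s-b^\circ}{a^\circ}\Big),\qquad f_1=(1-\chi+\kappa\chi)\mathsf A+(1-\kappa)\chi\mathsf K.
\]
Then $\int f_1\,ds=1$. Since $\mathsf A=\mathsf A^\circ$ where $\chi<1$,
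\[
f_1-\mathsf A^\circ=\kappa\chi(\mathsf A-\mathsf K)+\chi(\mathsf K-\mathsf A^\circ).
\]
We have $\int\chi\mathsf K\,dy=\int\phi_\kappa(z)j(z,s)\,dz$, where $j(z,s)$ is the value of $\chi/(b^\circ_y+za^\circ_y)$ at the point $y$ with $b^\circ+za^\circ=s$. The function $j$ is smooth on $[-1,1]\times S$. Analogous formulas hold for $\mathsf A^\circ$ and $\mathsf A$, with the arcsine density in place of $\phi_\kappa$. Hence the error $e=\int f_1\,dy-\mu$ is smooth, has zero integral, is supported in a fixed compact interval $S''\subset(s_1,s_2)$, and tends to $0$ uniformly as $\kappa\to0$.

Fix a smooth function $k(y,s)$, compactly supported in $\{|s-b^\circ|<a^\circ/2\}$, with $\int k\,dy=1$ for $s\in S''$. Then
\[
f_2=f_1-\p_s\Big(k\int_{s_1}^se\,ds'\Big)
\]
has marginals $1$ and $\mu$. On the support of $k$, $f_1$ is bounded below uniformly in $\kappa\le\frac12$. So $f_2>0$ on $B$ for small $\kappa$, and $f_2$ defines a finger state.

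{\bf 2.} We now redistribute almost all of the mass. Let $\zeta$ be smooth and supported in the interior of $I'\times S'$, with $0\le\zeta<1$. Let $P(y)\le1$ and $Q(s)\le\mu(s)$ be the marginals of $\zeta f_2$. The marginals of $f_2$ are fixed, so the mass $d$ of $(1-\zeta)f_2$ can be made arbitrarily small by choosing first $I'$ and $S'$, and then $\zeta$.

The measure $\Pi_1=P(y)\frac{Q(s)}{\mu(s)}\Pi$ has marginals at most $P$ and $Q$, and it is within $2d$ of $\Pi$ in total variation. Adding the normalized product of the two deficits gives a measure $\Pi_2$ with marginals exactly $P$ and $Q$, within $3d$ of $\Pi$. Take smooth partitions of unity $\{\chi_i\}$ on $I$ and $\{\chi_j'\}$ on $S$ with small supports, and set
\[
g(y,s)=\sum_{i,j}\Pi_2(\chi_i\otimes\chi_j')\,\frac{P\chi_i(y)}{\int P\chi_i}\,\frac{Q\chi'_j(s)}{\int Q\chi_j'},
\]
omitting terms with a zero denominator. Then $g$ is smooth, nonnegative, and supported in $I'\times S'$. It has marginals $P$ and $Q$, and it is weakly close to $\Pi_2$. Thus $f=(1-\zeta)f_2+g$ defines a finger state and is as close to $\Pi$ as we wish.
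\end{proof}

\section{Overturning in periodic channel and infinite cylinder}\label{sec:IPM}
Let $I_0\subset J$ be a bounded open interval. We call $g(y)$ a \emph{mixture} of $\rho_s$ on $I_0$ if $g=\rho_s$ outside $I_0$ and
\bq\label{mixture}
g(y)=\int_{I_0}\rho_s(z)\,\Pi_y(dz)\quad\text{on }I_0,
\eq
where $\Pi=\Pi_y(dz)\,dy$ is a positive measure on $I_0\times I_0$ whose two marginals are Lebesgue measure. Examples are the functions equimeasurable with $\rho_s$ on $I_0$, such as the reflection of $\rho_s$ about the midpoint. Another is the constant equal to the average of $\rho_s$ over $I_0$. We denote by $H^{-1}$ the dual of $H^1(\Omega)$.

\begin{theo}[Complete overturning]\label{theo:main}
Let $\rho_s'>0$ on $I_0$, and let $g$ be a mixture of $\rho_s$ on $I_0$. For every $3\le m\in\Nn$ and $\kappa>0$ there is $C>0$ with the following property. For each $\eps\in(0,\frac12)$, equation \eqref{IPM} has a smooth solution on an interval $[0,T]$ with $T\le C|\log\eps|$ such that
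\[
\|\rho(0)-\rho_s\|_{H^m}\le\eps,\qquad \|\rho(T)-g\|_{H^{-1}}\le\kappa.
\]
The initial density is the composition of $\rho_s$ with an area-preserving diffeomorphism of $\Omega$. If $g$ is equimeasurable with $\rho_s$ on $I_0$, then $H^{-1}$ can be replaced by $L^2$.
\end{theo}

\begin{coro}\label{coro:channel}
Let $\Omega=\T\times(-1,1)$, $\rho_s'>0$ on $(-1,1)$, and $3\le m\in\Nn$.

(i) The supremum of $\|\rho(t)-\rho_s\|_{L^2}$, over all smooth solutions with $\|\rho(0)-\rho_s\|_{H^m}\le\eps$ and all $t\ge0$ in their lifespan, converges to $\|\rho_s(-y)-\rho_s(y)\|_{L^2(\Omega)}$ as $\eps\to0$.

(ii) A function $g(y)$ is the weak $L^2$ limit of a sequence $\rho_n(t_n)$, where $t_n\geq 0$ and the $\rho_n$ are smooth solutions with $\rho_n(0)\to\rho_s$ in $H^m$, if and only if $g$ is a mixture of $\rho_s$ on $(-1,1)$.
\end{coro}

\begin{coro}\label{coro:ancient}
Let $\Omega=\T\times(-1,1)$, $\inf\rho_s'>0$, and $\rho_s''(\pm1)=\rho_s^{(4)}(\pm1)=0$. Then the solutions in Theorem \ref{theo:main} can be chosen to be smooth on $(-\infty,T]$ and to converge to $\rho_s$ in $C^1(\overline\Omega)$ as $t\to-\infty$. In particular, there are global smooth solutions that converge to the stable state $-\rho_s(y)$ as $t\to+\infty$ and whose data are arbitrarily close in $L^2$ to the inverted state $-\rho_s(-y)$.
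\end{coro}

These results follow from Section \ref{sec:TFE} and the next theorem, in which $I$ and $\delta$ are as in that section.

\begin{theo}[Thin-finger limit]\label{theo:limit}
Let $\vr^0$ be a finger state, let $\vr$ be given by Theorem \ref{theo:TFE}, and let $3\le m\in\Nn$. Set $T_N=\frac{m+3}\delta\log N$. For all large $N\in\Nn$, the solution of \eqref{IPM} with $\rho(x,y,0)=\vr^0(Nx,y)$ is smooth on $[-T_N,0]$, and
\[
\sup_{\Omega\times[-T_N,0]}|\rho(x,y,t)-\vr(Nx,y,t)|+\|\rho(-T_N)-\rho_s\|_{H^m}\le CN^{-2}.
\]
\end{theo}

\subsection{Approximate solutions}
Let $\vp=\p_x^{-1}\proj\vr\in\cD$. The linearization of \eqref{TFE} appears to lose a derivative. We solve it by writing the perturbation as a displacement.

\begin{lemm}\label{lemm:linear}
Let $g,h\in\cD$ with $\bar h=0$. The problem
\bq\label{linear}
\p_t\eta+\{\vp,\eta\}+\{\phi,\vr\}=g,\qquad \phi=\p_x^{-1}(\proj\eta+h),\qquad \eta(0)=0
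\eq
has a solution $\eta\in\cP$ such that $\proj\eta,\,\phi\in\cD$ and all spatial derivatives of $\eta$ are bounded.
\end{lemm}
\begin{proof}
Let $\mathsf D=\p_t+\{\vp,\cdot\}$, and solve $\mathsf D\eta^\flat=g$ with $\eta^\flat(0)=0$. Since $\vp,g\in\cD$, we have $\eta^\flat\in\cP$. We seek $\eta=\eta^\flat+\{F,\vr\}$ with $F(0)=0$. By the Jacobi identity and $\mathsf D\vr=0$, we have $\mathsf D\{F,\vr\}=\{\mathsf DF,\vr\}$. So it suffices to solve $\mathsf DF=-\phi$.

Put $\zeta=F_x$. Since $\vp_x=\vr-\bar\vr$,
\[
\p_x\mathsf DF=\mathsf D\zeta-\{F,\vr\}-\bar\vr_y\zeta,\qquad -\phi_x=-\proj\{F,\vr\}-\proj\eta^\flat-h.
\]
Apply $\proj$ to the first identity and compare with the second. The terms $\proj\{F,\vr\}$ cancel, and $\mathsf DF=-\phi$ is equivalent to
\bq\label{zeta}
\p_t\zeta+\proj\{\vp,\zeta\}-\bar\vr_y\zeta=-\proj\eta^\flat-h,\qquad \p_t\bar F=-\overline{\{\vp,\p_x^{-1}\zeta\}}.
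\eq
The operator $\proj$ is an orthogonal projection that commutes with derivatives. The energy method for transport equations therefore gives a smooth solution $\zeta$, with $\zeta(0)=0$ and $\bar\zeta=0$, supported in $\T\times I$. Since $\bar\vr_y-\rho_s'\in\cD$ and $\rho_s'>0$ on $I$,
\[
-\frac{d}{dt}\|\zeta\|_{H^k}\le C_ke^{\delta t/2}\|\zeta\|_{H^k}+C_k\|\zeta\|_{H^{k-1}}+\|\proj\eta^\flat+h\|_{H^k},
\]
where the middle term is absent for $k=0$. By induction $\zeta\in\cP$, and so $F,\eta,\phi\in\cP$.

Returning to \eqref{linear} and using $\cP\cdot\cD\subset\cD$, we find $\p_t\eta-\rho_s'\proj\eta\in\cD$. Taking the average in $x$ shows that all derivatives of $\bar\eta$ are bounded. Applying $\proj$ and Duhamel's formula, with $\rho_s'\ge\delta$ on $I$, gives $\proj\eta\in\cD$. Hence $\phi\in\cD$.
\end{proof}

Set $(\vr_0,\vp_0)=(\vr,\vp)$. For $j\ge1$, let $(\vr_j,\vp_j)$ be given by Lemma \ref{lemm:linear} with
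\[
g=-\sum_{0<i<j}\{\vp_i,\vr_{j-i}\},\qquad h=h_j:=-\p_x^{-1}\p_y^2\vp_{j-1}.
\]
For an integer $n$ to be chosen, let $(\vr^a,\vp^a)=\sum_{j=0}^nN^{-2j}(\vr_j,\vp_j)$. This solves \eqref{scaled} up to order $N^{-2n-2}$. In the original variables we define
\[
\rho^a=\vr^a(Nx,y,t),\qquad \psi^a=N^{-1}\vp^a(Nx,y,t),\qquad u^a=\na^\perp\psi^a,
\]
\[
p^a=-\int_0^y\overline{\vr^a}\,dy'-N^{-2}(\p_x^{-1}\p_y\vp^a)(Nx,y,t).
\]
Then $\rho^a(x,y,0)=\vr^0(Nx,y)$, and $(\rho^a,u^a)=(\rho_s,0)$ for $y\notin I$. Moreover,
\bq\label{residual}
\p_t\rho^a+u^a\cdot\na\rho^a=R_1,\qquad u^a+\na p^a+\rho^ae_2=R_2,
\eq
where
\[
R_1=\sum_{\substack{i,j\le n\\ i+j>n}}N^{-2(i+j)}\{\vp_i,\vr_j\}(Nx,y,t),\qquad R_2=N^{-2n-2}h_{n+1}(Nx,y,t)e_2.
\]
Therefore
\bq\label{Rsmall}
\cR:=\sup_{t\le0}\big(\|R_1\|_{H^m}+\|R_2\|_{H^m}\big)\le C_nN^{m-2n-2}.
\eq
There is a constant $\Lambda$, \emph{independent of $n$}, such that for $N\ge N_0(n)$ and all $t\le0$,
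\bq\label{Lambda}
|\na^2p^a|+|\p_xu^a_1|+|\p_yu_2^a|+N|\p_yu_1^a|+N^{-1}|\p_xu_2^a|+N^{-1}|\na\rho^a|\le\Lambda.
\eq
Indeed, the terms with $j=0$ satisfy this bound, and the others carry an additional factor $N^{-2}$. After increasing $N_0(n)$, the derivatives of $\na\rho^a$, $\na u^a$, and $\na^2p^a$ up to order $m$ are bounded by $N^{m+2}$.

\subsection{A priori estimates}
\begin{prop}\label{prop:shadow}
If $n$ is large enough and then $N$ is large enough, the solution of \eqref{IPM} with $\rho(0)=\rho^a(0)$ is smooth on $[-T_N,0]$ and satisfies $\|\rho-\rho^a\|_{H^m}\le N^{-2}$ there.
\end{prop}
\begin{proof}
All constants and exponents in this proof are independent of $n$, and $N$ is taken large depending on $n$. Let $\eta=\rho-\rho^a$, $v=u-u^a$, and $q=p-p^a$. Then $\eta(0)=0$ and
\bq\label{diff}
\p_t\eta+u\cdot\na\eta+v\cdot\na\rho^a=-R_1,\qquad v+\na q=-\eta e_2-R_2.
\eq
The second equation is a Helmholtz decomposition, so for $0\le k\le m$,
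\bq\label{Helm}
\|v\|_{H^k}+\|\na q\|_{H^k}\le C(\|\eta\|_{H^k}+\cR).
\eq
We work on the largest interval $(-T^*,0]$, with $T^*\le T_N$, on which the solution exists and
\bq\label{boot}
\|\eta\|_{H^m}\le N^{-K}.
\eq
The exponent $K\ge3$ will be fixed in Step 2. We take $n$ so large that $\cR\le N^{-K}$.

{\bf 1.} We begin with the $L^2$ estimate, using the displacement variables of \cite{Zheng}. Let $D^a=\p_t+u^a\cdot\na$, solve $D^aF=\psi-\psi^a$ with $F(0)=0$, and set
\[
\xi=\na^\perp F,\qquad \eta^\flat=\eta+\xi\cdot\na\rho^a.
\]
The field $\xi$ is divergence-free and tangent to $\p\Omega$, and $D^a\xi=\xi\cdot\na u^a+v$. From \eqref{residual} and \eqref{diff} we get
\begin{align*}
D^a\eta^\flat&=-v\cdot\na\eta-R_1+\xi\cdot\na R_1,\\
D^a\xi+\na q&=-(\na^2p^a)\xi-\eta^\flat e_2+\xi\cdot\na R_2-R_2.
\end{align*}
The large coefficient $\na\rho^a$ does not appear in these equations. Let $X=\|\xi\|_{L^2}+\|\eta^\flat\|_{L^2}$, so that $\|\eta\|_{L^2}\le CNX$. By \eqref{Helm} and \eqref{boot},
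\[
\|v\cdot\na\eta\|_{L^2}\le CN^{-3}(NX+\cR).
\]
Since $\xi$ is orthogonal to $\na q$, \eqref{Lambda} gives $|X'|\le C(X+\cR)$. Hence
\bq\label{low}
\|\eta(t)\|_{L^2}\le CNe^{C|t|}\cR.
\eq

{\bf 2.} For the top-order estimate, set $\theta=\na^\perp\eta$ and $\tau=\na^\perp\rho^a$. Applying $\na^\perp$ to the first equation in \eqref{diff} gives
\[
\p_t\theta+u\cdot\na\theta-\theta\cdot\na u+v\cdot\na\tau-\tau\cdot\na v=-\na^\perp R_1.
\]
We substitute Darcy's law for $u^a$ and $v$ in $\theta\cdot\na u^a+\tau\cdot\na v$. The buoyancy terms cancel, because $\theta\cdot\na\rho^a+\tau\cdot\na\eta=0$. This leaves
\bq\label{theta}
\p_t\theta+u\cdot\na\theta+(\na^2p^a)\theta+(\tau\cdot\na)\na q
=\theta\cdot\na(v+R_2)-v\cdot\na\tau-\tau\cdot\na R_2-\na^\perp R_1.
\eq
Choose intervals $I\Subset I_1\Subset I_2\Subset I_3\Subset J$. Let $\omega(y)$ be smooth, with $N^{-1}\le\omega\le1$, $|\omega'|\le C$, $\omega=N^{-1}$ on $I$, and $\omega=1$ outside $I_1$. Define
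\[
Z^2=\sum_{|\alpha|=m-1}\|\omega^{\alpha_1}\p^\alpha\theta\|_{L^2}^2,\qquad \p^\alpha=\p_x^{\alpha_1}\p_y^{\alpha_2}.
\]
Then
\bq\label{equiv}
\|\eta\|_{H^m}\le N^m(Z+\|\eta\|_{L^2}).
\eq
We apply $\p^\alpha$ to \eqref{theta} and test with $\omega^{2\alpha_1}\p^\alpha\theta$. A contribution is called harmless if it is bounded by
\[
N^C\big(\|\eta\|_{H^{m-1}}+\cR+\|\eta\|_{H^m}^2\big)\|\eta\|_{H^m}.
\]
Since $H^{m-1}$ is an algebra, \eqref{Helm} shows that the right side of \eqref{theta} is harmless. The term $v\cdot\na\theta$ is harmless after an integration by parts and the usual commutator estimate. So is every term in which a derivative falls on $\na u^a$, $\na^2p^a$, or $\tau$. The main transport term $u^a\cdot\na\p^\alpha\theta$ contributes nothing, because $\omega$ is constant on the support of $u^a$. Three terms remain.

The first is $(\na^2p^a)\p^\alpha\theta$, which contributes at most $\Lambda Z^2$. The second is the leading part of the commutator with $u^a\cdot\na$,
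\[
\alpha_1\big(\p_xu_1^a\,\p^\alpha+\p_xu_2^a\,\p^{\alpha-e_1+e_2}\big)\theta+\alpha_2\big(\p_yu_1^a\,\p^{\alpha+e_1-e_2}+\p_yu_2^a\,\p^\alpha\big)\theta.
\]
It is supported where $\omega=N^{-1}$, and the powers of $N$ in \eqref{Lambda} match those in the weights. Its contribution is at most $C\Lambda Z^2$.

The third is the pressure term
\[
\int_\Omega\omega^{2\alpha_1}\p^\alpha\theta\cdot(\tau\cdot\na)\na\p^\alpha q.
\]
We split it using $\chi\in C_c^\infty(J)$ with $0\le\chi\le1$ and $\chi=1$ on $I_3$. In the part containing $\chi$, we write $(\tau\cdot\na)\na\p^\alpha q$ as $\na(\tau\cdot\na\p^\alpha q)$ minus a term containing $\na\tau$, and integrate by parts using $\dv\theta=0$. At most $m$ derivatives then fall on $q$, so this part is harmless by \eqref{Helm}.

On the support of $1-\chi$ we have $\omega=1$ and $|\tau|=|\rho_s'|\le C$. Take $\tilde\chi\in C_c^\infty(I_2)$ with $\tilde\chi=1$ on $I_1$, and decompose $q$ according to $\eta=\tilde\chi\eta+(1-\tilde\chi)\eta$. The pressure generated by $\tilde\chi\eta$ is harmonic outside $\T\times I_2$ and has zero Neumann data on $\p\Omega$. Outside $\T\times I_3$, its derivatives are therefore controlled by $\|\eta\|_{L^2}$. For the rest we use the boundedness of the Helmholtz projection on $H^m$, together with
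\[
\|(1-\tilde\chi)\eta\|_{H^m}\le C(Z+\|\eta\|_{H^{m-1}}).
\]
We obtain
\[
\|\na^{m+1}q\|_{L^2(y\notin I_3)}\le C(Z+\|\eta\|_{H^{m-1}}+\cR).
\]
So the part containing $1-\chi$ is at most $CZ^2$ plus a harmless term. Altogether,
\[
\Big|\frac d{dt}Z^2\Big|\le C_1Z^2+N^{C_1}\big(\|\eta\|_{H^{m-1}}+\cR+\|\eta\|_{H^m}^2\big)\|\eta\|_{H^m},
\]
where $C_1$ does not depend on $K$. Fix $K=C_1+2m+3$. Interpolation gives
\[
\|\eta\|_{H^{m-1}}\le N^{-K}\|\eta\|_{H^m}+CN^{K(m-1)}\|\eta\|_{L^2}.
\]
Using this with \eqref{boot}, \eqref{equiv}, and Young's inequality, we arrive at
\bq\label{high}
\Big|\frac d{dt}Z^2\Big|\le C_2Z^2+N^{C_2}\big(\|\eta\|_{L^2}^2+\cR^2\big).
\eq

{\bf 3.} By \eqref{low}, \eqref{equiv}, \eqref{high}, and Gr\"onwall's inequality,
\[
\|\eta(t)\|_{H^m}\le N^{C_3}e^{C_3T_N}\cR=N^{C_4}\cR\quad\text{on }(-T^*,0],
\]
with $C_4$ independent of $n$. By \eqref{Rsmall}, we can fix $n$ so that the right side is at most $N^{-K-1}$ for all large $N$. This improves \eqref{boot}. By the continuation criterion, $T^*=T_N$ and the solution is smooth on $[-T_N,0]$.
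\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{theo:limit}]
Fix $n$ as in Proposition \ref{prop:shadow}. The correctors $\vr_j$ are bounded, so $|\rho^a-\vr(Nx,y,t)|\le CN^{-2}$. The functions $\vr-\rho_s$ and $\proj\vr_j$ belong to $\cD$, while $\bar\vr_j$ is independent of $x$ and has bounded derivatives. Hence
\[
\|\rho^a(-T_N)-\rho_s\|_{H^m}\le CN^m(1+T_N)^Ce^{-\delta T_N}+CN^{-2}\le CN^{-2}.
\]
Proposition \ref{prop:shadow} transfers both bounds to $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $\Pi$ be the measure in \eqref{mixture}, and let $I\subset I_0$ be a compact interval. Apply the increasing affine map from $\overline{I_0}$ onto $I$ to both variables of $\Pi$, normalize the mass to $|I|$, and then apply $\rho_s$ to the second variable. This gives a measure on $I\times S$ with marginals $dy$ and $\mu(s)ds$, to which Proposition \ref{prop:dense} applies. Letting $I$ exhaust $I_0$, we obtain finger states $\vr^0_j$ such that $\overline{\vr^0_j}\rightharpoonup g$ in $L^2(I_0)$.

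The functions $\vr_j^0$ are uniformly bounded on $\T\times I_0$, so $\vr^0_j(Nx,y)-\overline{\vr^0_j}=O(N^{-1})$ in $H^{-1}$. Thus $\|\vr_j^0(Nx,y)-g\|_{H^{-1}}\le\kappa$ for one large $j$ and all large $N$. If $g$ is equimeasurable with $\rho_s$ on $I_0$, then for every $N$,
\[
\|\vr^0_j(Nx,y)-g\|_{L^2(\Omega)}^2=4\pi\int_{I_0}\big(g-\overline{\vr^0_j}\big)g\,dy,
\]
and the right side tends to $0$ as $j\to\infty$.

Fix such a $j$. Apply Theorem \ref{theo:limit} with $N=\max\{N_0,\lceil\eps^{-1}\rceil\}$, where $N_0$ is so large that $CN^{-2}\le N^{-1}$ for $N\geq N_0$, and shift time by $T=T_N$. This gives the asserted solution.

Finally, the TFE velocity belongs to $\cD$, so its flow converges as $t\to-\infty$ to an area-preserving diffeomorphism $\Phi$ with $\vr^0_j=\rho_s\circ\Phi$. Rescaling in $x$ and composing with the IPM flow gives the statement about $\rho(0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:channel}]
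For a smooth solution, $\rho(t)$ lies within $\|\rho(0)-\rho_s\|_{L^2}$ of a rearrangement of $\rho_s$. By the Hardy--Littlewood inequality, the rearrangement farthest from $\rho_s$ in $L^2$ is $\rho_s(-y)$. This gives the upper bound in (i). The lower bound is Theorem \ref{theo:main} with $g=\rho_s(-y)$.

In (ii), Theorem \ref{theo:main} shows that every mixture is such a limit. Conversely, the joint distributions of $(y,\rho_n(t_n))$ converge along a subsequence to a measure whose marginals are $dy$ and the distribution of $\rho_s$. Since $\rho_s$ is strictly increasing, this measure represents $g$ in the form \eqref{mixture}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:ancient}]
Let $H^3_e$ be the space of $\eta\in H^3(\Omega)$ with $\eta=\p_y^2\eta=0$ on $\p\Omega$. We use \cite[Proposition 3.9 and Theorem 3.2]{BMN} with $m=3$. These results concern a profile $\sigma\in H^5((-1,1))$ with $\sup\sigma'<0$ and $\sigma''(\pm1)=\sigma^{(4)}(\pm1)=0$, and they assert the following. A perturbation of $\sigma$ in $H^3_e$ remains in $H^3_e$ throughout its lifespan. If it is small enough in $H^3$, the solution is global, stays bounded in $H^3$, and converges in $L^2$ to the decreasing rearrangement of its initial density.

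Take $\sigma=-\rho_s$, and let $\tilde\rho(t)=-\rho(-t)$, where $\rho$ is given by Theorem \ref{theo:limit}. At $t=0$ the perturbation $\tilde\rho-\sigma$ vanishes near $\p\Omega$, so it belongs to $H^3_e$. At $t=T_N$ it is of size $O(N^{-2})$ in $H^3_e$. For large $N$, $\tilde\rho$ is therefore global and smooth. It converges in $L^2$ to its decreasing rearrangement, which is $\sigma$. By interpolation with the $H^3$ bound, the convergence holds in $C^1(\overline\Omega)$. The last assertion is the case $I_0=(-1,1)$, $g=\rho_s(-y)$.
\end{proof}

\begin{rema}
The solutions constructed above are even in $x$, so they also solve \eqref{IPM} in the rectangle $(0,\pi)\times(-1,1)$ with impermeable walls. By continuous dependence on the data, the estimates in Theorem \ref{theo:main} hold, with $2\eps$ and $2\kappa$, on an open set of initial data in $\rho_s+H^m$, with no symmetry required.
\end{rema}

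\appendix
\section{A linear Riemann--Hilbert problem}
The following facts are classical. The weighted bound in (ii) is the easy direction of the Helson--Szeg\H o theorem \cite{HS}. We include the proofs for completeness.

\begin{lemm}\label{lemm:RH}
Let $q\in C^\infty(\T)$ be real and odd, and consider the equation
\bq\label{RH}
\cH v+\lambda-qv=h,\qquad \av v=0,
\eq
for a real function $v$ and a real constant $\lambda$.

(i) Let $k\ge0$ and $0<\alpha<1$. For each real $h\in C^{k,\alpha}(\T)$ there is a unique solution $(v,\lambda)\in C^{k,\alpha}\times\Rr$. It satisfies $\|v\|_{C^{k,\alpha}}+|\lambda|\le C\|h\|_{C^{k,\alpha}}$, where $C$ depends only on $k$, $\alpha$, and $\|q\|_{C^{k,\alpha}}$. If $h$ is even, then $v$ is odd.

(ii) There are $\alpha>0$ and $C$, depending only on $\|q\|_{L^\infty}$, such that every smooth solution with $\lambda=0$ satisfies $\int_E|v|\le C|E|^\alpha\|h\|_{L^\infty}$ for all arcs $E\subset\T$.
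\end{lemm}
\begin{proof}
Let $\Gamma=\arctan q$, $\Gamma_0=\max|\Gamma|<\pi/2$, and $M=\exp(-\cH\Gamma+i\Gamma)$. Then $M$ is holomorphic and nonvanishing in the disc, and $M(0)=1$. Set $Y=v+i(\cH v+\lambda)$ and $G=Y/M$. Problem \eqref{RH} says exactly that $G$ is holomorphic, $\RE G(0)=0$, and
\[
G_2:=\IM G=h\cos\Gamma/|M|\quad\text{on }\T.
\]
Thus $G=i(G_2+i\cH G_2)$. This proves existence and uniqueness, and the estimate in (i) follows from the boundedness of $\cH$ on $C^{k,\alpha}$. The parity statement follows from uniqueness.

For (ii), the mean value property gives $\cos(r\Gamma_0)\av{|M|^r}\le\RE\av{M^r}=1$ whenever $|r|\Gamma_0<\pi/2$. We use this for $r=-1$ and for some $r>1$. If $\lambda=0$, then $G(0)=0$, so $\av{G^2M}=0$. With $G_1=\RE G$, the real part of this identity is
\[
\av{(G_1^2-G_2^2)\RE M}=2\av{G_1G_2\IM M}.
\]
Since $\RE M\ge|M|\cos\Gamma_0$, Young's inequality gives
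\[
\av{|Y|^2/|M|}=\av{|G|^2|M|}\le C\av{G_2^2|M|}\le C\|h\|_{L^\infty}^2\av{|M|^{-1}}\le C\|h\|_{L^\infty}^2.
\]
By the Cauchy--Schwarz and H\"older inequalities,
\[
\int_E|v|\le C\|h\|_{L^\infty}\Big(\int_E|M|\Big)^{1/2}\le C\|h\|_{L^\infty}|E|^{(1-1/r)/2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster, and M. P. Coiculescu, \emph{Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing}, arXiv:2609.16470.
\bibitem{AJ} A. Armiti-Juber, \emph{On the limit of a two-phase flow problem in thin porous media domains of Brinkman-type}, arXiv:2003.04812.
\bibitem{BMN} S. A. Banihashemi, S. Mohammadkhani, and H. Q. Nguyen, \emph{Sharp stability and instability of stratified steady states for the incompressible porous media equation}, arXiv:2609.37397.
\bibitem{BCSW} R. Bianchini, T. Crin-Barat, L.-Y. Shou, and S. Wang, \emph{Sharp asymptotic stability of the IPM equation in $\Rr^2$ via isopycnal coordinates}, arXiv:2611.06241.
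\bibitem{BJPW} R. Bianchini, M. J. Jo, J. Park, and S. Wang, \emph{Sharp asymptotic stability of the incompressible porous media equation}, arXiv:2505.05165.
\bibitem{BFR} A. M. Bloch, H. Flaschka, and T. Ratiu, \emph{A Schur--Horn--Kostant convexity theorem for the diffeomorphism group of the annulus}, Invent. Math. 113 (1993).
\bibitem{Brockett} R. W. Brockett, \emph{Dynamical systems that sort lists, diagonalize matrices, and solve linear programming problems}, Linear Algebra Appl. 146 (1991).
\bibitem{CCF} \'A. Castro, D. C\'ordoba, and D. Faraco, \emph{Mixing solutions for the Muskat problem}, Invent. Math. 226 (2021).
\bibitem{CCL} \'A. Castro, D. C\'ordoba, and D. Lear, \emph{Global existence of quasi-stratified solutions for the confined IPM equation}, Arch. Ration. Mech. Anal. 232 (2019).
\bibitem{CFG} \'A. Castro, D. Faraco, and B. Gebhard, \emph{Entropy solutions to macroscopic IPM}, arXiv:2309.03637.
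\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, arXiv:2410.22920.
\bibitem{Dai} M. Dai, \emph{Finite-time blowup for 2D unforced IPM}, arXiv:2610.06712.
\bibitem{Elgindi} T. M. Elgindi, \emph{On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation}, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{Grenier} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{HS} H. Helson and G. Szeg\H o, \emph{A problem in prediction theory}, Ann. Mat. Pura Appl. 51 (1960).
\bibitem{Kerov} S. Kerov, \emph{Interlacing measures}, in Kirillov's Seminar on Representation Theory, Amer. Math. Soc., 1998.
\bibitem{KM} B. Khesin and K. Modin, \emph{The Toda flow as a porous medium equation}, arXiv:2207.10214.
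\bibitem{KY} A. Kiselev and Y. Yao, \emph{Small scale formations in the incompressible porous media equation}, Arch. Ration. Mech. Anal. 247 (2023).
\bibitem{LL} S. Li and Y. Li, \emph{Sharp asymptotic stability of the incompressible porous medium equation on the whole plane}, arXiv:2611.14130.
\bibitem{MO} G. Menon and F. Otto, \emph{Dynamic scaling in miscible viscous fingering}, Comm. Math. Phys. 257 (2005).
\bibitem{Otto} F. Otto, \emph{Evolution of microstructure in unstable porous media flow: a relaxational approach}, Comm. Pure Appl. Math. 52 (1999).
\bibitem{Park} J. Park, \emph{Stability analysis of the incompressible porous media equation and the Stokes transport system via energy structure}, Calc. Var. Partial Differential Equations (2025).
\bibitem{PTE} Y. Petrova, S. Tikhomirov, and Y. Efendiev, \emph{Propagating terrace in a two-tubes model of gravitational fingering}, arXiv:2401.05981.
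\bibitem{Sze} L. Sz\'ekelyhidi Jr., \emph{Relaxation of the incompressible porous media equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem{Teshukov} V. M. Teshukov, \emph{On the hyperbolicity of long-wave equations}, Dokl. Akad. Nauk SSSR 284 (1985).
\bibitem{Wooding} R. A. Wooding, \emph{Growth of fingers at an unstable diffusing interface in a porous medium or Hele-Shaw cell}, J. Fluid Mech. 39 (1969).
\bibitem{Yortsos} Y. C. Yortsos, \emph{A theoretical analysis of vertical flow equilibrium}, Transp. Porous Media 18 (1995).
\bibitem{Zheng} F. Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing}, arXiv:2610.06544.
\end{thebibliography}

\end{document}
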